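\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\Cyl}{\mathcal C}
\newcommand{\PMF}{\mathcal{PMF}}
\newcommand{\MF}{\mathcal{MF}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\diag}{diag}

\title[The Veech dichotomy and limits in $\PMF$]{A converse to the Veech dichotomy, and limits in $\PMF$ of Teichm\"uller rays}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

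\begin{abstract}
A flat surface satisfies the Veech dichotomy if every direction is periodic or uniquely ergodic. We show that
a) in every genus, a surface satisfying the dichotomy has an orbit closure of rank one,
b) for abelian differentials with one zero, and for quadratic differentials in the principal stratum, the dichotomy is equivalent to the lattice property, and
c) in higher rank, either some direction contains both a cylinder and a minimal component, or uncountably many minimal directions are nonergodic and give Teichm\"uller rays with no limit in $\PMF$.
We also prove a square root law for the limit set of any ray whose vertical foliation has no cylinder. It implies that a ray with minimal ergodic vertical foliation always accumulates at that foliation.
\end{abstract}

\maketitle

\section{Introduction}

Let $q$ be a quadratic differential of area one on a closed Riemann surface, holomorphic except for simple poles. Let $S$ be the surface punctured at the poles, which we assume is hyperbolic. Each direction $\theta$ determines a measured foliation $F_\theta$ by straight lines, and a Teichm\"uller ray along which the leaves of $F_\theta$ are contracted. Masur \cite{Ma} found the limit of this ray in Thurston's boundary $\PMF$ in two cases. If $\theta$ is \emph{periodic}, meaning that the cylinders in that direction fill the surface, the limit is the \emph{barycenter}, the sum of their core curves. If $F_\theta$ is uniquely ergodic and has no saddle connections, the limit is $[F_\theta]$. In other cases there may be no limit \cite{Le,LLR,BLMR,LMR}. Chaika, Masur and Wolf \cite{CMW} exhibited several kinds of limit sets using Veech's minimal nonergodic foliations on two tori glued along a slit \cite{V1}.

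One would like to know on which surfaces such phenomena are absent. We say that $q$ satisfies the \emph{Veech dichotomy}, or has optimal dynamics, if every direction is periodic or uniquely ergodic. Veech \cite{V2} proved this for \emph{lattice surfaces}, those whose stabilizer in $SL_2(\R)$ is a lattice. The converse problem is to describe the surfaces that satisfy the dichotomy; see \cite{HMSZ}. For abelian differentials in genus two they are the lattice surfaces, by McMullen \cite{Mc} and Cheung--Masur \cite{CM}. In higher genus Smillie and Weiss \cite{SW2} found others, which are branched covers of lattice surfaces. For related examples see \cite{CHM,LN}.

All these examples have orbit closures of \emph{rank one}. This means that inside the closure of the $GL_2^+(\R)$ orbit, the absolute periods can be deformed only by linear maps of the plane. Our main result is that this is always so.

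\begin{thm}\label{thm:rank}
If $q$ satisfies the Veech dichotomy, then its orbit closure has rank one.
\end{thm}

\begin{cor}\label{cor:lattice}
Suppose $q$ is the square of an abelian differential with a single zero, or that all singularities of $q$ have odd order. Then $q$ satisfies the Veech dichotomy if and only if it is a lattice surface.
\end{cor}

The second case includes the principal stratum, which is open and dense among all quadratic differentials. Theorem~\ref{thm:rank} follows from a more precise statement.

\begin{thm}\label{thm:alt}
Suppose the orbit closure of $q$ has rank at least two. Then at least one of the following holds.
\begin{enumerate}
\item Some direction contains both a cylinder and a minimal component.
\item There are uncountably many directions $\theta$ without saddle connections such that $F_\theta$ is not ergodic and the limit set of its ray contains two mutually singular measured foliations.
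\end{enumerate}
\end{thm}

Our last theorem concerns an arbitrary ray. Suppose $q$ has no vertical cylinder, and write its vertical foliation as the sum $G_1+\dots+G_k$ of its ergodic components. For $p\in(0,\infty)^k$ let $q_p$ have vertical foliation $\sum p_iG_i$ and the same horizontal foliation as $q$. Let $\Lambda_p\subset\PMF$ be the limit set of the ray of $q_p$.

\begin{thm}\label{thm:sqrt}
There is $K$, independent of $p$, such that for each $j$ the set $\Lambda_p$ contains a point $[\sum c_iG_i]$ with
$$c_j\geq \sqrt{p_j}/K\qquad\text{and}\qquad 0\le c_i\leq K\sqrt{p_i}\quad\text{for all } i.$$
In particular, if the ray converges, the weights of its limit are proportional to the numbers $\sqrt{p_i}$ up to bounded factors.
\end{thm}

\begin{cor}\label{cor:masur}
A minimal ergodic measured foliation lies in the limit set of every ray of which it is the vertical foliation. Every minimal foliation that is not uniquely ergodic carries a transverse measure for which some ray fails to converge to its own vertical foliation.
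\end{cor}

The first statement was observed in the examples of \cite{CMW,LLR}. The second is a converse to Masur's theorem.

\begin{rem}
The closest earlier results to Theorem~\ref{thm:rank} are these. A surface is \emph{completely periodic} if every direction containing a cylinder is periodic. Wright \cite{Wr} showed that rank one implies complete periodicity, and that a higher rank orbit closure contains \emph{some} surface that is not completely periodic. The latter says nothing about a given surface, since complete periodicity does not pass to limits. Masur and Smillie \cite{MS} found nonergodic directions on almost every surface in a stratum, apart from a few small strata. Gottlieb Fenves \cite{GF}, building on \cite{LNW}, proved that a completely periodic translation surface is a lattice surface if parallel cylinders always have commensurable moduli. The dichotomy considered here places no condition on the moduli, and our construction makes use of their incommensurability.
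\end{rem}

\begin{rem}
Rank one does not imply the dichotomy, as the slit tori of \cite{V1} show. By \cite{SW2}, Corollary~\ref{cor:lattice} does not extend to all strata. We do not prove that alternative (2) of Theorem~\ref{thm:alt} holds on the surfaces that satisfy (1).
\end{rem}

As in \cite{MS,CMW}, we obtain an invariant set as a limit of subsurfaces that exchange a summable amount of area. A general orbit closure need not contain slit tori. We use instead two disjoint families of cylinders in different directions that nearly fill the surface, in the spirit of the alternating constructions of \cite{CM,LLR}. The difficulty is to pass from one such pair to a much better one \emph{on the same surface} while exchanging little area. Density of the orbit gives no control on the exchange. We show that if one can shear the horizontal cylinders by unequal amounts, then long vertical horocycles allow one to shear the vertical cylinders and to stretch the horizontal ones. An argument with Galois conjugates supplies the first shear.

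Section 2 contains background. Section 3 defines the pairs and proves that they exist, and Section 4 shows how to improve a pair. Theorems~\ref{thm:rank} and \ref{thm:alt} are proved in Section 5. Theorem~\ref{thm:sqrt} is proved in Section 6, which depends only on Section 2.

\begin{notation}
The area of a set $E$ is $|E|$. Cylinders are open and maximal. For $x\in\R^n$, $\hull(x)$ is the smallest subspace defined over $\Q$ that contains $x$. By Kronecker's theorem, $sx$ accumulates modulo $\ZZ^n$ at every point of $\hull(x)$ as $s\to\infty$. Products and quotients of vectors are taken coordinatewise. We set
$$g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad v_s=\begin{pmatrix}1&0\\s&1\end{pmatrix}.$$
\end{notation}

\section{Orbit closures and invariant sets}

\subsection{Orbit closures}
Let $\M$ be the closure of $GL_2^+(\R)q$ in its stratum. If $q$ is not the square of an abelian differential, periods are taken on the orientation double cover, and the results quoted below are applied there.

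By \cite{EM,EMM}, in period coordinates $\M$ is locally a finite union of subspaces $T\otimes\CC$, where $T$ is a real subspace of relative cohomology. The \emph{rank} of $\M$ is half the dimension of the image of $T$ in absolute cohomology. A point of $\M$ is \emph{smooth} if only one subspace passes through it. The other points form a closed invariant nowhere dense set, so the orbit of $q$ consists of smooth points.

Saddle connections or cylinders on a smooth point are \emph{$\M$-parallel} if they stay parallel on all nearby surfaces of $\M$. Equivalently, they define proportional functionals on $T$. A smooth point is \emph{generic} if any two parallel saddle connections on it are $\M$-parallel. Generic points are dense, by Baire's theorem.

We use three further results.
\begin{itemize}
\item Shearing or stretching all the cylinders in one direction, and leaving the rest of the surface alone, gives a path in $\M$. In a periodic direction one may also shear a single class of $\M$-parallel cylinders \cite[Theorem 1.1, Lemma 4.11]{Wr}.
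\item If the rank is at least two, some horizontally periodic surface in $\M$ has two horizontal cylinders that are not $\M$-parallel \cite[Theorem 1.10]{Wr}.
\item The closure of every $u_s$-orbit contains a horizontally periodic surface \cite{SW1}.
\end{itemize}
At a point that is not smooth, the first two statements refer to one of the subspaces through it.

\begin{lem}\label{lem:continue}
Let $Y_t$, $t\geq0$, be a path in the stratum that is real analytic in period coordinates. Suppose $Y_0$ is a smooth point and $Y_t\in\M$ for small $t$. Then for all $t$ outside a discrete set, $Y_t$ is a smooth point of $\M$ with the same subspace $T$.
\end{lem}

\begin{proof}
The periods of $Y_t$ lie in $T\otimes\CC$ for all $t$, by analyticity. The set of $t$ for which $\M$ contains a neighborhood of $Y_t$ in $T\otimes\CC$ is open. It is also closed, because $\M$ is closed and locally a finite union of subspaces. Lying in a second subspace is locally an analytic condition on $t$. It fails at $t=0$, so it holds only on a discrete set.
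\end{proof}

We write $Y_k\to Y$ for convergence in the stratum. It is realized by piecewise affine homeomorphisms $\phi_k:Y\to Y_k$ that respect singularities and whose derivatives tend uniformly to $\pm I$. We call these \emph{comparison maps}.

\subsection{Invariant sets}
Cutting a surface along all saddle connections in a direction $\theta$ leaves finitely many open connected pieces. Each is a cylinder or a \emph{minimal component}, in which every infinite half-leaf is dense. A measurable set or function is \emph{$\theta$-invariant} if it is constant along almost every leaf of $F_\theta$. For a bounded invariant function $\varphi\geq0$, we write $\varphi F_\theta$ for the foliation with its transverse measure multiplied by $\varphi$.

Let $\Pi$ be a parallelogram and $E\subset\Pi$. Suppose that for every vector $z$ parallel to a side of $\Pi$, the points $x\in\Pi\cap(\Pi-z)$ with $1_E(x)\neq1_E(x+z)$ have area at most $\delta$. Join pairs of points of $\Pi$ by two segments parallel to the sides, and integrate over all pairs. This gives
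\begin{equation}\label{eq:fubini}
\min(|E|,|\Pi\setminus E|)\leq4\delta.
\end{equation}

\begin{lem}\label{lem:angle}
Given $c,\alpha>0$ there is $\eta>0$ with the following property. If $E,E'\subset q$ are invariant in directions making an angle at least $\alpha$, and $c\leq|E|\leq1-c$, then $|E\triangle E'|\geq\eta$.
\end{lem}

\begin{proof}
Otherwise there are such sets with $|E_n\triangle E_n'|\to0$, and we may assume that their directions converge. Apply \eqref{eq:fubini} to embedded parallelograms with sides in the two directions. Along a subsequence, every regular point has a neighborhood in which the density of $E_n$ tends to $0$ or to $1$. The surface is connected, so $|E_n|$ tends to $0$ or $1$, a contradiction.
\end{proof}

\begin{lem}\label{lem:weak}
Suppose $E_n\subset q$ is $\theta_n$-invariant, $\theta_n\to\theta$, and $1_{E_n}\to\varphi$ weakly in $L^2$. Then $\varphi$ is $\theta$-invariant and $1_{E_n}F_{\theta_n}\to\varphi F_\theta$ in $\MF$.
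\end{lem}

\begin{proof}
Invariance is the vanishing of a distributional derivative, which passes to the limit. The intersection number of one of these foliations with a closed curve is the total transverse measure of the segments in a flat geodesic representative of the curve. For a segment parallel to $\theta$ the measures tend to zero. For a short regular segment transverse to $\theta$, the measure is the area of $E_n$ in a thin flow box over the segment, divided by the length of the box. These numbers converge to the corresponding number for $\varphi$. Short pieces near the singularities contribute uniformly little.
\end{proof}

We also need the following fact \cite[Section 6]{Wa}, which builds on \cite{LM}. Let $G=\sum G_i$ be the decomposition of a measured foliation into ergodic components, and let $P\in\MF$. Then
\begin{equation}\label{eq:dominate}
i(P,\cdot)\leq i(G,\cdot)\quad\Longleftrightarrow\quad P=\sum c_iG_i\ \text{ with }0\leq c_i\leq1.
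\end{equation}

\section{Pairs of cylinder families}

From here through Section 5 we assume that $\M$ has rank at least two. The constant $c>0$ in the next definition depends only on $\M$ and is fixed in Proposition~\ref{prop:exist}.

\begin{defin}\label{def:pair}
Let $Y\in\M$ be a smooth point of area one. Let $C$ be a nonempty union of horizontal cylinders and $D$ a nonempty union of vertical cylinders, each cylinder having area greater than $c$. We call $(C,D)$ an \emph{$\eps$-pair} if the following hold.
\begin{enumerate}
\item $C$ is the union of all horizontal cylinders disjoint from $D$.
\item Every horizontal separatrix that does not enter $D$ is a saddle connection, and these saddle connections are all $\M$-parallel.
\item Follow each horizontal separatrix until it enters $D$ or ends, and let $\lambda$ be the sum of the lengths so obtained. Every cylinder of $D$ has width greater than $\lambda/\eps$.
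\item Conditions (1)--(3) also hold with $C,D$ exchanged and the two directions exchanged. The corresponding sum of lengths is denoted $\lambda'$.
\end{enumerate}
\end{defin}

The cylinders of $C$ are bounded by the saddle connections in (2), so they are $\M$-parallel. The same holds for $D$.

\begin{lem}\label{lem:open}
Suppose $Y$ carries an $\eps$-pair $(C,D)$, and $Y_k\to Y$ are surfaces of area one in $\M$. Then there are $r_k\to I$ in $SL_2(\R)$ such that $r_kY_k$ carries an $\eps$-pair for large $k$. Its two families differ from the images of $C,D$ under the comparison maps by sets of area tending to zero.
\end{lem}

\begin{proof}
The saddle connections in (2), and their vertical counterparts, persist as two parallel families. Choose $r_k$ to make them horizontal and vertical. They bound the same collection of cylinders as on $Y$. The horizontal ones still miss the core curves of $D$, and so they miss $D$. Each of the finitely many other horizontal separatrices still enters $D$, after nearly the same length. The same is true in the vertical direction, and the inequalities in the definition are strict.
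\end{proof}

\subsection{Existence of pairs}
On a given surface, let $\Cyl_\theta$ denote the union of the cylinders in direction $\theta$. Call two cylinder directions \emph{disjoint} if $\Cyl_\theta\cap\Cyl_{\theta'}=\emptyset$.

\begin{lem}\label{lem:sweep}
Some generic $Y\in\M$ has disjoint cylinder directions $\theta,\theta'$ such that $\Cyl_{\theta'}$ meets every minimal component in direction $\theta$ and misses every saddle connection in direction $\theta$, and likewise with $\theta,\theta'$ exchanged.
\end{lem}

\begin{proof}
The tangent vector to the shear of a family of parallel cylinders is nonzero on exactly those saddle connections and closed leaves that cross the family. On a generic surface, a tangent vector to $\M$ vanishes on all saddle connections and closed leaves in a given direction, or on none. So on a generic surface we have:

\smallskip
(a) \emph{If two cylinder directions are disjoint, the cylinders of each miss all saddle connections of the other. If they are distinct and not disjoint, every cylinder of each meets a cylinder of the other.}
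\smallskip

Take a horizontally periodic surface with horizontal cylinders $C_1,C_2$ that are not $\M$-parallel, and let $Y$ be a nearby generic surface. The shear of the class of $C_2$ is tangent to $\M$ and vanishes on the core of $C_1$. It therefore vanishes on every closed leaf of $Y$ parallel to $C_1$, so these leaves all miss $C_2$. By (a), the directions of $C_1$ and $C_2$ on $Y$ are disjoint. We work on $Y$ from now on.

\smallskip
(b) \emph{A minimal component $N$ in direction $\theta$ contains cylinders $R_k$ whose directions tend to $\theta$ and which eventually meet any given nonempty open subset of $N$.}
\smallskip

To see this, take $\theta$ horizontal and let $u_{s_k}Y$ converge to a horizontally periodic surface. The horizontal saddle connections of $Y$ converge to unions of horizontal saddle connections. So the horizontal cylinders of the limit persist on $u_{s_k}Y$ as cylinders that miss the horizontal saddle connections and cover nearly all the area. One of them lies in the image of $N$ and has area bounded below. Let $R_k\subset N$ be its preimage. The vertical component of its holonomy is nonzero and tends to zero. Hence its length tends to infinity and its direction tends to $\theta$. Any weak limit of $1_{R_k}$ is a nonzero invariant function on $N$, and so has full support in $N$. This proves (b).

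\smallskip
(c) \emph{Suppose $\theta',\theta''$ are both disjoint from $\theta$. If $\Cyl_{\theta'}$ and $\Cyl_{\theta''}$ meet a common minimal component in direction $\theta$, then they meet the same minimal components.}
\smallskip

Indeed, by (b) the common component contains a cylinder, in a new direction $\psi$, that meets both families. By (a), $\psi$ is disjoint from $\theta$. So each cylinder in direction $\psi$, $\theta'$ or $\theta''$ lies in a single minimal component. Again by (a), every cylinder of $\Cyl_{\theta'}$ meets a cylinder of $\Cyl_\psi$, which in turn meets $\Cyl_{\theta''}$. By symmetry (c) follows.

Now fix a cylinder direction $\theta'$ that is disjoint from some other one. For $\theta$ disjoint from $\theta'$, let $U(\theta)$ be the union of the minimal components in direction $\theta$ that meet $\Cyl_{\theta'}$. The number of triangles in a triangulation of $U(\theta)$ by saddle connections is its total angle at the singularities divided by $\pi$. Choose $\theta$ to maximize this number. We claim that $U(\theta)$ contains every minimal component.

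If not, let $\psi$ be the direction of a cylinder in an omitted component. By (a) and (c), $\Cyl_\psi$ misses $U(\theta)$. In particular $\psi$ is disjoint from $\theta'$. Let $N$ be a minimal component in $U(\theta)$. The cylinders $R_k\subset N$ of (b) miss $\Cyl_\psi$, so by (a) they miss all saddle connections in direction $\psi$. They become dense in $N$ and their directions tend to $\theta\neq\psi$, so no such saddle connection enters $N$. Hence $U(\theta)\subset U(\psi)$, and a triangulation of the first extends to the second. By Lemma~\ref{lem:angle}, applied on $Y$, their areas differ. This contradicts maximality and proves the claim.

By (c), the cylinders of \emph{every} direction disjoint from $\theta$ now meet all minimal components in direction $\theta$. Keep $\theta$ fixed and choose $\theta'$ anew by the same maximization. The resulting directions have the required properties.
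\end{proof}

\begin{prop}\label{prop:exist}
There is $c>0$ such that for every $\eps>0$ some surface in $SL_2(\R)q$ carries an $\eps$-pair.
\end{prop}

\begin{proof}
In Lemma~\ref{lem:sweep} make $\theta$ horizontal and $\theta'$ vertical, and put $C=\Cyl_\theta$ and $D=\Cyl_{\theta'}$. Conditions (1) and (2) hold in both directions. Multiply the heights in $C$ by $1+t/|C|$ and the widths in $D$ by $1+t/|D|$. This path is linear in period coordinates and tangent to $\M$, so Lemma~\ref{lem:continue} applies. It changes neither topological foliation, and it does not change $\lambda$ or $\lambda'$. So (3) holds in both directions for large $t$.

After rescaling to area one, the area of each cylinder of $C$ and $D$ has a positive limit as $t\to\infty$. Take $c$ less than all these limits. Then $\M$ contains surfaces with $\eps$-pairs for every $\eps$. The orbit of $q$ is dense, so Lemma~\ref{lem:open} finishes the proof.
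\end{proof}

\subsection{Surfaces with two periodic directions}
Suppose $Z$ has area one and is both horizontally and vertically periodic. Let $A_i$ be its horizontal cylinders, with heights $h_i$, circumferences $a_i$ and moduli $m_i=h_i/a_i$. Let $B_j$ be its vertical cylinders, with widths $w_j$, circumferences $b_j$ and moduli $m_j'=w_j/b_j$. The set $A_i\cap B_j$ consists of some number $Q_{ij}$ of rectangles of size $w_j\times h_i$. Thus
$$a=Qw,\qquad b=Q^Th.$$
Gluing rectangles in the same pattern defines a surface $Z(\tilde h,\tilde w)$ for any positive vectors $\tilde h,\tilde w$.

\begin{lem}\label{lem:mostly}
Suppose $(C,D)$ is an $\eps$-pair on $Z$.
\begin{enumerate}
\item Each horizontal cylinder outside $C$ has all but a fraction $2\eps$ of its area in $D$. Each vertical cylinder outside $D$ has all but a fraction $2\eps$ of its area in $C$. In particular $|Z\setminus(C\cup D)|\leq2\eps$.
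\item The circumferences of the cylinders of $C$ add up to at most $\lambda$, and those of $D$ to at most $\lambda'$. If $A_i\subset C$ and $B_j\subset D$, then $m_im_j'>\eps^{-2}$.
\end{enumerate}
\end{lem}

\begin{proof}
A closed horizontal leaf outside $C$ crosses $D$. Take a segment of it between two consecutive crossings, and slide the segment vertically. Its ends move along saddle connections in $\partial D$, so there is a first moment when the closed segment contains a singularity. At that moment it consists of segments counted in $\lambda$, each used at most twice. Its length is therefore at most $2\lambda$. Each crossing of a cylinder of $D$ has length greater than $\lambda/\eps$. This and the symmetric argument prove (1).

The boundary of $C$ consists of saddle connections counted in $\lambda$, which bounds the circumferences. Hence $m_i>\lambda'/(\eps\lambda)$, and similarly $m_j'>\lambda/(\eps\lambda')$. This proves (2).
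\end{proof}

\section{Shearing and stretching}

In this section $Z\in SL_2(\R)q$ is periodic in both coordinate directions and carries an $\eps$-pair $(C,D)$. We write $D^c$ for the complement of $D$.

A \emph{horizontal function} is a function $f$ on $Z$ taking a constant value $f_i$ on each $A_i$. Let $Z^f$ be the result of applying $u_{f_i}$ to $A_i$ for every $i$. This twists $A_i$ by $f_im_i$ full turns, so it depends only on $fm$ modulo integers. Vertical functions and their shears are defined in the same way, using $v_s$. If $f$ is horizontal, let $\bar f$ be the vertical function obtained by averaging $f$ over each vertical cylinder:
$$\bar f_j=\frac1{b_j}\sum_iQ_{ij}h_if_i.$$
If $f$ is vertical, $\bar f$ denotes its average over the horizontal cylinders. For horizontal $f$, the core curve of $B_j$ has holonomy
\begin{equation}\label{eq:tilt}
b_j(\bar f_j,1)
\end{equation}
on $Z^f$.

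\subsection{Keeping track of the exchanged area}

\begin{defin}
Let $E$ be a subset of a surface $Y$. We say that $(Y,E)$ is \emph{reached at cost $r$} if there are $\gamma_k\in SL_2(\R)$ with $\gamma_kZ\to Y$, and comparison maps $\phi_k$, such that
$$\limsup_k|\phi_k(E)\triangle\gamma_kC|\leq r.$$
A horizontal function $f$ is \emph{available at cost $r$} if $(Z^{tf},C)$ is reached at cost $r$ for every $t\in\R$. For vertical functions we make the same definition with $D^c$ in place of $C$.
\end{defin}

The collection of $(Y,E)$ reached at cost $r$ is invariant under $SL_2(\R)$. By a diagonal argument it is closed under limits in which the surfaces converge and the subsets converge in measure. Altering $E$ by a set of area $\delta$ adds at most $\delta$ to the cost.

\begin{lem}\label{lem:first}
A horizontal function $f$ with $fm\in\hull(m)$ is available at cost $0$. A vertical function $f$ with $fm'\in\hull(m')$ is available at cost $2\eps$. If $f$ is available at any cost, then $\bar f$ is constant on $D$ when $f$ is horizontal, and constant on $C$ when $f$ is vertical.
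\end{lem}

\begin{proof}
The surface $u_sZ$ is obtained from $Z$ by twisting through $sm$, and $C$ is preserved. So the first statement is Kronecker's theorem. The second follows in the same way, since $|C\triangle D^c|\leq2\eps$.

If $f$ is horizontal and available, then $Z^{tf}\in\M$ for all $t$. The cylinders of $D$ are $\M$-parallel, so by \eqref{eq:tilt} $\bar f$ is constant on $D$. The vertical case is symmetric.
\end{proof}

The next lemma is an explicit instance of the shearing arguments used for unipotent flows. The use of rational functions in part (2) is similar to \cite[Section 4]{Wr}.

\begin{lem}\label{lem:drift}
Suppose the horizontal function $f$ is available at cost $r$.
\begin{enumerate}
\item If $1+tf>0$ and
$$Z_t=Z\Big(h(1+tf),\ \frac{w}{1+t\bar f}\Big),$$
then $(Z_t,D^c)$ is reached at cost $r+2\eps$.
\item The indicator function of each level set of $\bar f$ is available at cost $r+2\eps$.
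\end{enumerate}
The symmetric statements hold for vertical functions.
\end{lem}

\begin{proof}
Put $n(t)=m'/(1+t\bar f)$. Given $y\in\hull(n(t))$, choose $s\to\infty$ and integer vectors $N=N(s)$ with $sn(t)-N\to y$. We claim that $v_sZ^{tf/s}$ converges to the surface obtained from $Z_t$ by twisting each $B_j$ through $y_j$ full turns.

On $v_sZ^{tf/s}$, each rectangle of $A_i\cap B_j$ has become a parallelogram with sides
$$(w_j,sw_j)\qquad\text{and}\qquad\big(tf_ih_i/s,\ h_i(1+tf_i)\big).$$
So $B_j$ has become an annulus with the following description. Take a periodic broken line made of sides of the second kind, with period
$$z_j=\big(t\bar f_jb_j/s,\ b_j(1+t\bar f_j)\big).$$
The annulus is the region between this line and its translate by $(w_j,sw_j)$, modulo $z_j$. Subtracting $N_jz_j$ from the translation vector changes neither the annulus nor its gluings. Since $N_j/s\to n_j(t)$, we find
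$$(w_j,sw_j)-N_jz_j\longrightarrow\Big(\frac{w_j}{1+t\bar f_j},\ y_jb_j(1+t\bar f_j)\Big).$$
The segments of the broken line converge to vertical segments of lengths $h_i(1+tf_i)$. Thus the annulus converges to the cylinder $B_j$ of $Z_t$, twisted through $y_j$, and the gluings agree. Triangulating each cylinder, with the endpoints of these segments as vertices, gives comparison maps that respect the annuli. This proves the claim.

The map $Z\to v_sZ^{tf/s}$ preserves area. The image of $C$ is reached at cost $r$, so the image of $D^c$ is reached at cost $r+2\eps$. The latter is a union of the annuli above. Hence every twist of $(Z_t,D^c)$ by a vector in $\hull(n(t))$ is reached at cost $r+2\eps$. Taking $y=0$ proves (1).

Let $W$ be the smallest rational subspace that contains $n(t)$ for all small $t$. A rational linear form that does not vanish on $W$ vanishes on $n(t)$ for only finitely many $t$. So $\hull(n(t))=W$ for all but countably many small $t$. Letting $t\to0$ through such values, we see that every twist of $(Z,D^c)$ by a vector in $W$ is reached at cost $r+2\eps$. The Taylor coefficients of $n(t)$ show that $m'\bar f^{\,k}\in W$ for all $k\geq0$. The indicator of a level set of $\bar f$ is a polynomial in $\bar f$. This proves (2).
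\end{proof}

\subsection{The first shear}
Lemma~\ref{lem:drift} is of use only when $\bar f$ is not constant. We find such a function by comparing $Z$ with the Thurston--Veech construction \cite{Th,V2}.

\begin{lem}\label{lem:galois}
There is $\eps_1>0$, depending only on $q$, such that if $\eps<\eps_1$ then one of the following exists:
\begin{itemize}
\item a horizontal function $f$ with $fm\in\hull(m)$ and $\bar f$ not constant;
\item a vertical function $f$ with $fm'\in\hull(m')$ and $\bar f$ not constant.
\end{itemize}
\end{lem}

\begin{proof}
The cross products of pairs of absolute periods of $q$ generate a finitely generated subgroup of $\R$, which is the same for all surfaces in $SL_2(\R)q$. Its algebraic elements form a finitely generated subgroup. So there is an integer $L\geq1$ such that $Lx$ is an algebraic integer for each such element $x$. Every product $a_ib_j$ is one of these cross products. Put $\eps_1=1/L$, and suppose that neither kind of function exists.

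Choose positive rational vectors $n\in\hull(m)$ and $n'\in\hull(m')$ close to $m$ and $m'$. The averages of the functions $n/m$ and $n'/m'$ are constants $\rho,\rho'$ close to $1$. That is,
$$Q^T(na)=\rho b,\qquad Q(n'b)=\rho'a.$$
So $a$ is a positive eigenvector, with eigenvalue $\mu=\rho\rho'$, of the rational matrix
$$P=Q\diag(n')Q^T\diag(n).$$
This matrix is nonnegative, and it is irreducible because $Z$ is connected. It is self-adjoint and positive semidefinite for the inner product $\langle x,y\rangle=\sum n_ix_iy_i$. By Perron--Frobenius, $\mu$ is a simple eigenvalue and all eigenvalues lie in $[0,\mu]$. Hence $\Q(\mu)$ is totally real, and $a$ is proportional to a vector $x$ with entries in $\Q(\mu)$.

Since $Z$ has area one, $\langle a,a\rangle=(na)\cdot Qw=\rho\,b\cdot w=\rho$. Therefore
\begin{equation}\label{eq:ab}
a_ib_j=\frac{a_i\,(Q^T(na))_j}{\langle a,a\rangle}=\frac{x_i\,(Q^T(nx))_j}{\langle x,x\rangle}\in\Q(\mu).
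\end{equation}
A Galois conjugate $\tilde x$ of $x$ is a real eigenvector of $P$. It satisfies
$$n_i\tilde x_i^2\leq\langle\tilde x,\tilde x\rangle,\qquad n_j'\,(Q^T(n\tilde x))_j^2\leq\langle P\tilde x,\tilde x\rangle\leq\mu\langle\tilde x,\tilde x\rangle.$$
By \eqref{eq:ab}, every conjugate of $a_ib_j$ has absolute value at most $(\mu/(n_in_j'))^{1/2}$. But the nonzero algebraic integer $La_ib_j$ has a conjugate of absolute value at least one. So $n_in_j'\leq L^2\mu$. Letting $n\to m$ and $n'\to m'$ gives $m_im_j'\leq L^2$ for all $i,j$. This contradicts Lemma~\ref{lem:mostly}(2).
\end{proof}

\subsection{Improving a pair}
Put $\eps_0=\min(\eps_1,c/10)$.

\begin{lem}\label{lem:pure}
If $\eps<\eps_0$, the horizontal function $1_C$ is available at cost $8\eps$.
\end{lem}

\begin{proof}
Write $\delta=2\eps$. Suppose first that the function $f$ given by Lemma~\ref{lem:galois} is vertical. By Lemma~\ref{lem:first} it is available at cost $\delta$, and $\bar f$ is constant on $C$. Let $U$ be a nonempty level set of $\bar f$ disjoint from $C$. By Lemma~\ref{lem:drift}, the horizontal function $1_U$ is available at cost $2\delta$. By Lemma~\ref{lem:mostly}, $|U\setminus D|\leq\delta|U|$.

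The average $\overline{1_U}$ takes a constant value $\kappa$ on $D$, and
$$\kappa=|U\cap D|/|D|\geq(1-\delta)|U|.$$
Let $V\supset D$ be the level set $\{\overline{1_U}=\kappa\}$. The vertical function $1_V$ is available at cost $3\delta$. Moreover
$$\kappa\,|V\setminus D|=|U\cap(V\setminus D)|\leq\delta|U|,\qquad\text{so}\qquad|V\setminus D|\leq\frac{\delta}{1-\delta}.$$
Thus the constant value of $\overline{1_V}$ on $C$ is at most $\delta/(c(1-\delta))<1/2$. On every other horizontal cylinder $\overline{1_V}\geq1-\delta>1/2$. So $C$ is a level set of $\overline{1_V}$, and $1_C$ is available at cost $4\delta$.

If $f$ is horizontal, it is available at cost $0$. The symmetric argument shows that $1_D$ is available at cost $3\delta$. The zero set of $\overline{1_D}$ is $C$, so again $1_C$ is available at cost $4\delta$.
\end{proof}

\begin{prop}\label{prop:improve}
Suppose $\eps<\eps_0$. For every $\eps'>0$ there is $\gamma\in SL_2(\R)$ such that $\gamma Z$ carries an $\eps'$-pair $(C',D')$ with $|C'\triangle\gamma C|<13\eps$.
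\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:drift}(1) to $f=1_C$, with $t\geq0$. Then $(Z_t,D^c)$ is reached at cost $10\eps$. In particular $Z_t\in\M$. By Lemma~\ref{lem:continue}, there are arbitrarily large $t$ for which $Z_t$ is smooth and the saddle connections in Definition~\ref{def:pair} remain $\M$-parallel. The pattern of rectangles is unchanged, so conditions (1) and (2) of the definition hold in both directions.

On $Z_t$ the heights of the cylinders of $C$ have been multiplied by $1+t$. The other heights, and hence $\lambda'$, are unchanged. The function $\bar f$ vanishes on $D$ and is at least $1/2$ elsewhere. So the widths in $D$ are unchanged, while the other widths, and hence $\lambda$, have been divided by at least $1+t/2$. The vertical cylinders keep their areas. Since $\bar f\leq1$, the cylinders of $C$ do not lose area.

It follows that $(C,D)$ is an $\eps'$-pair on $Z_t$ for a suitable large $t$, and that $(Z_t,C)$ is reached at cost $12\eps$. Lemma~\ref{lem:open} transfers this pair to the approximating surfaces in the orbit of $Z$.
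\end{proof}

\section{Proof of Theorems \ref{thm:rank} and \ref{thm:alt}}

Assume that alternative (1) of Theorem~\ref{thm:alt} fails, so that $q$ is completely periodic. Then Section 4 applies to every pair on every surface in the orbit of $q$.

An \emph{$\eps$-pair on $q$} will mean the preimage in $q$ of an $\eps$-pair on some $\gamma q$, with $\gamma\in SL_2(\R)$. It has two directions, that of $C$ and that of $D$. Lengths and angles are now measured on $q$. For a periodic direction $\theta$, let $\Gamma(\theta)\in\MF$ be the sum of the core curves, scaled to have flat length one.

\subsection{Twisting}
The first lemma controls the direction of the improved pair. The second will locate the limit points in $\PMF$.

\begin{lem}\label{lem:step}
Let $(C,D)$ be an $\eps$-pair on $q$ with $\eps<\eps_0$, and let $\theta$ be either of its directions. For all $\eps',\alpha>0$ there is an $\eps'$-pair $(C',D')$ on $q$ with $|C'\triangle C|<17\eps$, one of whose directions is within $\alpha$ of $\theta$.
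\end{lem}

\begin{proof}
Let $Z$ and $\gamma$ be as in Proposition~\ref{prop:improve}, and suppose $\theta$ is horizontal on $Z$. Let $s\to\infty$ with $sm\to0$ modulo integers. Then $u_sZ\to Z$, by comparison maps that respect $C$. So $\gamma u_sZ\to\gamma Z$. By Lemma~\ref{lem:open} there are $r_s\to I$ such that $r_s\gamma u_sZ$ carries an $\eps'$-pair whose first family is within $13\eps$ of the image of $C$.

On $Z$, the directions of this pair are those of $u_{-s}\gamma^{-1}r_s^{-1}e$, where $e$ runs over the two coordinate vectors. For at least one $e$ the vector $\gamma^{-1}e$ is not horizontal, and the corresponding direction tends to the horizontal.

If $\theta$ is vertical, use $v_s$ and $D^c$ in place of $u_s$ and $C$. Passing from $C$ to $D^c$ and back adds at most $4\eps$.
\end{proof}

\begin{lem}\label{lem:bary}
Let $(C,D)$ be an $\eps$-pair on $q$. There are $\eps$-pairs $(C_k,D)$ on $q$ such that the direction $\theta_k$ of $C_k$ tends to the direction of $D$, and $\Gamma(\theta_k)$ converges to a weighted multicurve parallel to $D$. All but $3\eps$ of the length of this multicurve is carried by the core curves of $D$. The same holds with $C$ and $D$ exchanged.
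\end{lem}

\begin{proof}
Take $s_k\to\infty$ with $v_{s_k}Z\to Z$, by comparison maps that respect the vertical cylinders. Lemma~\ref{lem:open} gives the pairs $(C_k,D)$. As in the last proof, $\theta_k$ tends to the vertical direction of $Z$.

Apply Lemma~\ref{lem:mostly} to $(C_k,D)$. Each core curve in direction $\theta_k$ outside $C_k$ has at most a fraction $2\eps$ of its length outside $D$. The core curves of $C_k$ together have at most $\eps$ times the length of one such curve. So at most $3\eps$ of the length of $\Gamma(\theta_k)$ lies outside $D$.

Each arc of $\Gamma(\theta_k)$ that crosses a vertical cylinder $B_j$ of $Z$ winds around it a number of times tending to infinity. Hence along a subsequence $\Gamma(\theta_k)$ converges to a weighted sum of the cores of the $B_j$. The length carried by the $j$th core is the limit of the length of $\Gamma(\theta_k)$ in $B_j$.
\end{proof}

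\subsection{Proof of Theorem \ref{thm:alt}}
Let $\psi_1,\psi_2,\dots$ be any sequence of directions that includes all directions of saddle connections. It suffices to find a direction as in (2) outside this sequence. Fix metrics on $\MF$ and on the Thurston compactification.

We construct $\delta_n$-pairs $(C_n,D_n)$ on $q$ with $\delta_1<\eps_0$ and $\delta_{n+1}\leq\delta_n/2$. The first comes from Proposition~\ref{prop:exist}. Suppose the $n$th is given. Put $R_n=D_n$ if $n$ is even, and $R_n=C_n$ if $n$ is odd.

First apply Lemma~\ref{lem:bary}, keeping the family $R_n$. We get a $\delta_n$-pair whose other direction $\theta_n$ is different from $\psi_n$, and for which $\Gamma(\theta_n)$ is within $1/n$ of a weighted multicurve $\Gamma_n'$ of length one. This multicurve is parallel to $R_n$ and has all but $3\delta_n$ of its length on the cores of $R_n$. The first family of the new pair differs from $C_n$ by area at most $4\delta_n$.

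By Masur's theorem \cite{Ma}, the ray in direction $\theta_n$ converges to $[\Gamma(\theta_n)]$. So we can choose $\alpha_n>0$ such that every direction $\theta$ within $2\alpha_n$ of $\theta_n$ has the following two properties:
\begin{itemize}
\item $\theta\neq\psi_n$;
\item at some time later than $n$, the ray in direction $\theta$ is within $1/n$ of $[\Gamma(\theta_n)]$.
\end{itemize}
Let $\eta_n$ be given by Lemma~\ref{lem:angle} for $c$ and $\alpha_n$. Choose $\delta_{n+1}<\min(\delta_n/2,\eta_n/50)$. Lemma~\ref{lem:step} gives a $\delta_{n+1}$-pair $(C_{n+1},D_{n+1})$ with a direction within $\alpha_n$ of $\theta_n$ and with
$$|C_{n+1}\triangle C_n|\leq21\delta_n.$$
This completes the induction.

The sets $C_n$ converge in measure to a set $E$ with $c\leq|E|\leq1-c$, and
\begin{equation}\label{eq:close}
|C_n\triangle E|\leq42\delta_n,\qquad|D_n^c\triangle E|\leq44\delta_n.
\end{equation}
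By Lemma~\ref{lem:angle}, the directions of $C_n$ and $D_n$ converge to a common limit $\theta$. By Lemma~\ref{lem:weak}, $E$ is $\theta$-invariant, so $F_\theta$ is not ergodic. By \eqref{eq:close} and the choice of $\delta_{n+1}$, both directions of the $(n+1)$st pair are within $\alpha_n$ of $\theta$. Hence $\theta$ is within $2\alpha_n$ of $\theta_n$ for every $n$. It follows that $\theta$ is none of the $\psi_n$, and that every accumulation point of $[\Gamma(\theta_n)]$ lies in the limit set of its ray.

Foliations of flat length one form a compact subset of $\MF$. Let $P$ be a limit of $\Gamma(\theta_n)$, and hence of $\Gamma_n'$, along a sequence of odd $n$. A core curve of $C_n$, scaled to length one, is the foliation of its cylinder divided by the area of that cylinder. These areas exceed $c$, and the part of $\Gamma_n'$ outside $C_n$ has length tending to zero. So Lemma~\ref{lem:weak} gives
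$$i(P,\cdot)\leq c^{-1}\,i(1_EF_\theta,\cdot).$$
By \eqref{eq:dominate}, $P$ is a combination of the ergodic components of $F_\theta$ carried by $E$. In the same way, a limit along even $n$ is a combination of the components carried by the complement of $E$. These two limit points are mutually singular. \qed

\subsection{Proof of Theorem \ref{thm:rank} and Corollary \ref{cor:lattice}}
Each alternative of Theorem~\ref{thm:alt} gives a direction that is neither periodic nor uniquely ergodic. This proves Theorem~\ref{thm:rank}.

In the strata of Corollary~\ref{cor:lattice}, the space of period coordinates injects into absolute cohomology. For a single zero this is clear. If all singularities have odd order, their preimages in the double cover are fixed by the involution, so there are no anti-invariant purely relative classes. Rank one therefore means that $\M$ has complex dimension two, and so is a single closed orbit. By Smillie's theorem (see \cite{SW1}), $q$ is then a lattice surface. The other implication is Veech's theorem \cite{V2}. \qed

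\section{Proof of Theorem \ref{thm:sqrt}}

Let $E_i\subset q$ be the invariant set that carries $G_i$. The differential $q_p$ is obtained by multiplying horizontal lengths by $p_i$ on $E_i$. Thus the identity map $q\to q_p$ is bi-Lipschitz, with derivative $\diag(p_i,1)$ almost everywhere on $E_i$. Write $\ell_t$ and $\Ext_t$ for hyperbolic and extremal length on $g_tq_p$. The constants $K_1,K_2,\dots$ below depend on $q$ but not on $p$.

\subsection{The upper bound}
Walsh \cite[Theorem 1]{Wa} proved that for every simple closed curve $\beta$,
$$\lim_{t\to\infty}e^{-2t}\Ext_t(\beta)=\sum_i\frac{i(p_iG_i,\beta)^2}{p_i|E_i|}.$$
The definition of extremal length gives $\ell_t(\beta)^2\leq2\pi|\chi(S)|\Ext_t(\beta)$. Hence
\begin{equation}\label{eq:upper}
\limsup_{t\to\infty}e^{-t}\ell_t(\beta)\leq K_1\sum_i\sqrt{p_i}\;i(G_i,\beta).
\end{equation}

\subsection{The lower bound}
Vorobets \cite{Vo} proved that for every $\delta>0$, a translation surface of area one contains disjoint cylinders of total area at least $1-\delta$, whose circumferences are bounded in terms of $\delta$ and the stratum. Fix $j$. Apply this with $\delta=|E_j|/2$ to $g_nq$, or to its double cover. We obtain cylinders $R_n\subset q$, with core curves $\sigma_n$ of holonomy $(x_n,y_n)$, such that
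$$|R_n\cap E_j|\geq1/K_2,\qquad|x_n|\leq K_2e^{-n},\qquad|y_n|\leq K_2e^n.$$
There is no vertical cylinder, so $x_n\neq0$. Only finitely many cylinders have length below a given bound, so $|y_n|\to\infty$.

Put $s_n=\log|y_n|$. On $g_{s_n}q$ the holonomy of $\sigma_n$ is $(x_n|y_n|,\pm1)$. So there the circumference and height of $R_n$ are bounded above and below. On that surface $E_j$ is invariant under vertical translations. It is also nearly invariant under horizontal translations of bounded length, because these have length $O(e^{-s_n})$ on $q$. By \eqref{eq:fubini}, applied to overlapping rectangles in $R_n$, the density of $E_j$ in $R_n$ can accumulate only at $0$ or $1$. It is bounded below, so
\begin{equation}\label{eq:inside}
|R_n\setminus E_j|\to0.
\end{equation}

Put $t_n=s_n-\frac12\log p_j$. The identity map $g_{s_n}q\to g_{t_n}q_p$ is conformal almost everywhere on $E_j$, and its dilatation is bounded independently of $n$. Consider the affine function on $R_n$ that goes from $0$ on one boundary to $1$ on the other. Its Dirichlet integral on $g_{s_n}q$ is bounded. By \eqref{eq:inside}, its Dirichlet integral on $g_{t_n}q_p$ differs from this by $o(1)$. Hence $\Ext_{t_n}(\sigma_n)\leq K_3$ for large $n$. So $\sigma_n$ has bounded hyperbolic length, and the collar lemma gives
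$$\ell_{t_n}(\beta)\geq i(\sigma_n,\beta)/K_4\qquad\text{for all }\beta.$$

Pass to a subsequence along which $1_{R_n}$ converges weakly. By Lemma~\ref{lem:weak}, \eqref{eq:inside} and ergodicity, the limit is $\kappa1_{E_j}$ with $\kappa\geq1/K_2$. The foliation of $R_n$ is $\sigma_n$ weighted by the height of $R_n$ on $q$, and this height is at most $1/|y_n|$. So Lemma~\ref{lem:weak} gives
$$\liminf_{n\to\infty} i(\sigma_n,\beta)/|y_n|\geq\kappa\,i(G_j,\beta).$$
Since $|y_n|=\sqrt{p_j}\,e^{t_n}$, we conclude that
\begin{equation}\label{eq:lower}
\liminf_{n\to\infty}e^{-t_n}\ell_{t_n}(\beta)\geq\frac{\sqrt{p_j}}{K_2K_4}\,i(G_j,\beta).
\end{equation}

By \eqref{eq:upper}, \eqref{eq:lower} and compactness of the Thurston compactification, a subsequence of $e^{-t_n}\ell_{t_n}$ converges to $i(P,\cdot)$ for a nonzero foliation $P$, and $[P]\in\Lambda_p$. Applying \eqref{eq:dominate} to \eqref{eq:upper} shows that $P=\sum c_iG_i$ with $c_i\leq K_1\sqrt{p_i}$. Applying it to \eqref{eq:lower} shows that $c_j\geq\sqrt{p_j}/(K_2K_4)$. \qed

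\subsection{Proof of Corollary \ref{cor:masur}}
The first statement is the case $k=1$ of Theorem~\ref{thm:sqrt}. For the second, choose $q$ with the given vertical foliation and a transverse measure that is not ergodic, so that $k\geq2$. Suppose the ray of $q_p$ converges to $[\sum p_iG_i]$. Theorem~\ref{thm:sqrt} with $j=2$ gives $p_1/p_2\leq K^2\sqrt{p_1/p_2}$. This fails when $p_1/p_2>K^4$. \qed

\end{document}
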